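\documentclass[11pt]{amsart}
\usepackage[marginratio=1:1]{geometry}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title[Zeros of ternary recurrences]{Zeros of ternary recurrences and of complete symmetric polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a non-degenerate ternary linear recurrence of complex numbers has at most six zeros. This is optimal. The bound six was known for rational sequences, while the best bound for complex sequences was $61$. We deduce that the criterion conjectured by Conca, Krattenthaler and Watanabe, for complete symmetric polynomials in three variables to have no common zero, is correct for every set of at least four degrees.
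\end{abstract}

\maketitle

\section{Introduction}

Let $R=\CC[t_1,\dots,t_n]$, with the symmetric group permuting the variables. An ideal generated by homogeneous symmetric polynomials contains a maximal regular sequence precisely when its only zero is the origin. Galetto, Geramita and Wehlau \cite{GGW} studied the degrees in which symmetric regular sequences exist, and much of their analysis concerns vanishing at roots of unity. When the polynomials are prescribed, the main difficulty is to decide whether there are common zeros of any other kind.

A basic test case is that of the complete symmetric polynomials $h_a$ in three variables. For a set $A$ of positive integers, consider the conditions
\begin{gather}
\gcd\{a+1:a\in A\}=1,\tag{$*$}\\
\text{there is no $N\geq3$ such that $a+2\equiv0$ or $1\pmod N$ for all $a\in A$.}\tag{\dag}
\end{gather}
Conca, Krattenthaler and Watanabe \cite[Conj.~2.17]{CKW} conjectured that $h_a,h_b,h_c$ is a regular sequence if and only if $\{a,b,c\}$ satisfies both. (Their third condition, $6\mid abc$, follows from these two.) Special cases appear in \cite{KM}. Fr\"oberg and Shapiro \cite{FS} related the question to a classical problem in number theory: at a fixed point the values of the $h_a$ satisfy a linear recurrence, and one wants to know how often such a sequence can vanish.

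A \emph{ternary recurrence} is a nonzero sequence $(f_m)_{m\in\ZZ}$ with $f_{m+3}=c_1f_{m+2}+c_2f_{m+1}+c_3f_m$ and $c_3\neq0$. It is \emph{non-degenerate} if no quotient of two distinct roots of $t^3-c_1t^2-c_2t-c_3$ is a root of unity. Berstel's sequence
$$f_0=f_1=0,\quad f_2=1,\quad f_{m+3}=2f_{m+2}-4f_{m+1}+4f_m$$
is non-degenerate and vanishes at $m=0,1,4,6,13,52$. Beukers \cite{B} proved that six is the largest possible number of zeros for sequences of rational numbers. For complex sequences, the best bound we know of is the bound $61$ of Beukers and Schlickewei \cite{BS}. See \cite{Schmidt} for higher orders. Our main result gives the exact answer.

\begin{theorem}\label{main}
A non-degenerate ternary recurrence of complex numbers has at most six zeros. Moreover, if $\alpha,\beta,w,u\in\CC^*$ and $w,u$ are not both roots of unity, then $\alpha w^m+\beta u^m=1$ has at most six solutions $m\in\ZZ$.
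\end{theorem}

In Theorem~\ref{hthm} we show that $(*)$ and $(\dag)$ are the correct criterion whenever $|A|\geq4$. We do not settle the original case $|A|=3$.

The proof is $2$-adic. There are three possibilities for the valuations of the terms $\alpha w^m$:
\begin{enumerate}
\item they are constant and positive, and then there are at most five solutions;
\item they are zero, and then there are at most six;
\item they increase, and then seven solutions force a large gap, which we exclude with heights.
\end{enumerate}

Close solutions are treated by Skolem's method, and the height inequality is a variant of the hypergeometric lemma of \cite{BS}. Working modulo $p^2$ and using the inertia group are ideas of Buium \cite{Buium} and Coleman \cite{Coleman}; see also \cite{DP}. The main difficulty here is that the ramification is arbitrary. We handle it by tilting to characteristic two, where we compare the solutions with Lech's identity $t^{2^j}+(1+t)^{2^j}=1$ \cite{Lech}. Tilting has been applied to related problems by Xie \cite{Xie} and Qiu \cite{Qiu}.

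\section{Configurations of solutions}

\subsection{The three types}

\begin{definition}
A \emph{configuration} over a field $K$ of characteristic zero consists of $\alpha,\beta,w,u\in K^*$ and a finite set $M\subset\ZZ$ with the following property: for $m\in M$, the elements $x_m=\alpha w^m$ and $y_m=\beta u^m$ satisfy $x_m+y_m=1$, and the $x_m$ are pairwise distinct. Its \emph{size} is $|M|$.
\end{definition}

\begin{theorem}\label{config}
Every configuration has size at most six.
\end{theorem}

The proof occupies Sections~\ref{sec:const}--\ref{sec:inc}. We first deduce Theorem~\ref{main}.

\begin{lemma}\label{double}
A complex sequence $(\alpha+\beta m)x^m+\gamma y^m$ with $\beta xy\ne0$ has at most three zeros.
\end{lemma}

\begin{proof}
As a function of a real variable $m$, the expression $|\alpha+\beta m|^2-|\gamma|^2|y/x|^{2m}$ is a quadratic polynomial or has nowhere vanishing third derivative. Apply Rolle's theorem.
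\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If two solutions $m\neq n$ have $x_m=x_n$, then $w^{m-n}=u^{m-n}=1$. So the second assertion follows from Theorem~\ref{config}. It gives the first one when three distinct roots occur in the sequence. Otherwise the sequence is as in Lemma~\ref{double}, or is a sum of two geometric progressions, or is a geometric progression times a polynomial of degree at most two. In the last two cases there are at most two zeros.
\end{proof}

The $\QQ$-algebra generated by $\alpha^{\pm1},\beta^{\pm1},w^{\pm1},u^{\pm1}$ and the $(x_m-x_n)^{-1}$ has a homomorphism to $\overline\QQ$. It therefore suffices to prove Theorem~\ref{config} over number fields.

Let $\CC_2$ be the completion of $\overline\QQ_2$, with valuation $v$ normalized by $v(2)=1$. On indices and on rational numbers we write $v_2$ instead. Consider a configuration over $\CC_2$ of size at least four, and put $T_m=(x_m:y_m:-1)$. Each point $(v(x_m),v(y_m))$ lies on one of the rays spanned by $(1,0)$, $(0,1)$, $(-1,-1)$. Two of the points lie on the same ray, and the points depend affinely on $m$, so all of them lie on that ray. We may permute the coordinates of the $T_m$ and replace $m$ by $-m$. Thus we may assume that $v(y_m)=0$ and $v(x_m)\geq0$ for $m\in M$, and that the configuration has one of the following types:
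\begin{itemize}
\item \emph{type I}: $v(x_m)$ is a positive constant;
\item \emph{type II}: $v(x_m)=0$;
\item \emph{type III}: $v(x_m)$ is strictly increasing.
\end{itemize}

\subsection{Principal units and tilting}

A unit $x$ of $\CC_2$ is the product of a root of unity of odd order and a principal unit $\langle x\rangle$. We write $\|Y\|=v(Y-1)$. For a principal unit $Y\neq1$ and $k\in\ZZ_2$, the binomial series gives
\begin{equation}\label{odd}
(Y^k-1)/(Y-1)\equiv k\pmod{Y-1}.
\end{equation}
So $\|Y^k\|$ depends only on $v_2(k)$. It increases strictly with $v_2(k)$ as long as it is finite, because
\begin{equation}\label{square}
\|Y^2\|=2\|Y\|\ \text{ if }\|Y\|<1,\qquad \|Y^2\|\geq2\ \text{ if }\|Y\|=1,\qquad \|Y^2\|=\|Y\|+1\ \text{ if }\|Y\|>1.
\end{equation}

Let $F$ be the tilt of $\CC_2$ \cite[\S3]{Scholze}. It is a perfect complete valued field of characteristic two, and it contains its residue field $\Bbbk=\overline\FF_2$. There is a continuous multiplicative surjection $F\to\CC_2$, $X\mapsto X^\sharp$, which preserves valuations and is additive modulo $2$ on the valuation ring $\mathcal O_F$. We need nothing else about $F$. Fix $\varpi\in F$ with $\varpi^\sharp=2$. We use the notation $\langle X\rangle$ and $\|Y\|$ in $F$ too. There \eqref{odd} still holds, and $\|Y^k\|=2^{v_2(k)}\|Y\|$.

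\begin{lemma}\label{tilt}
Let $X,Y\in\mathcal O_F$.
\begin{enumerate}
\item We have $\min(2,\|X^\sharp\|)=\min(2,\|X\|)$. If $\|X\|<2$, then $X^\sharp-1$ and $(X-1)^\sharp$ agree up to terms of higher valuation.
\item If $X^\sharp+Y^\sharp=1$, then $X+Y+1\equiv\varpi\sqrt{(1+X)(1+Y)}\pmod{\varpi^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Squaring $(\sqrt X+\sqrt Y)^\sharp\equiv(\sqrt X)^\sharp+(\sqrt Y)^\sharp\pmod2$ gives
$$(X+Y)^\sharp\equiv X^\sharp+Y^\sharp+2(\sqrt{XY})^\sharp\pmod4.$$
Applying this to $1$ and $X-1$ proves (1). For (2), put $E=X+Y+1$ and apply it to both sides of $X+Y=1+E$. We get $(E/\varpi)^\sharp\equiv(\sqrt{XY+E})^\sharp\pmod 2$, and $XY+E=(1+X)(1+Y)$.
\end{proof}

\section{Configurations of constant valuation}\label{sec:const}

In this section the configuration has type I or II, and $\tau=v(x_m)$.

\subsection{Neighbors}
Put $W=\langle w\rangle$, $U=\langle u\rangle$ and $r_m=x_m/y_m$. For distinct $m,n\in M$, let $d(m,n)=v(x_m-x_n)-\tau$. Then
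$$d(m,n)=v(r_m/r_n-1)=v(w^{m-n}-1)=v(u^{m-n}-1)-\tau.$$

\begin{definition}
Distinct $m,n\in M$ are \emph{neighbors} if $d(m,n)>0$. The \emph{level} of such a pair is $v_2(m-n)$, and the pair is \emph{close} if $d(m,n)\geq2$. Being equal or neighbors is an equivalence relation, whose classes we call \emph{discs}. A \emph{cluster} is a nonempty intersection of a disc with a residue class modulo some $2^j$, $j\geq0$.
\end{definition}

If $m$ and $m+k$ are neighbors, then $w^k=W^k$ and $u^k=U^k$. Hence $d(m,m+k)=\|W^k\|$ and
\begin{equation}\label{psi}
r_m=-\psi(k),\qquad\text{where}\quad\psi(k)=(U^k-1)/(W^k-1).
\end{equation}
By \eqref{odd}, we have
\begin{equation}\label{psiodd}
v\bigl(\psi(ok)/\psi(k)-1\bigr)\geq\|W^k\|\qquad\text{for }o\in\ZZ_2^*.
\end{equation}

\begin{lemma}\label{cluster}
Two pairs of neighbors of the same level $s$ lie in one disc and in one residue class modulo $2^s$. Consequently, no level occurs in two disjoint clusters, and exactly $|C|-1$ levels occur in a cluster $C$.
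\end{lemma}

\begin{proof}
If $m$ and $n$ belong to the two pairs, then \eqref{psi} and \eqref{psiodd} give $v(r_m/r_n-1)\geq\|W^{2^s}\|$. This proves the first assertion. It follows that a cluster containing one pair contains the other. For the last assertion, split $C$ into two clusters at its lowest level and use induction.
\end{proof}

\begin{lemma}\label{close}
The following statements hold.
\begin{enumerate}
\item If $d(m,n)>1$, then $v(r_m/r^*-1)=d(m,n)-1$, where $r^*=-\log U/\log W$.
\item If $1<d(m,m')<d(n,n')$, then $m\ne n$ and $d(m,n)=d(m,m')-1$.
\item No element of $M$ lies in two pairs of neighbors of consecutive levels.
\item There is at most one close pair.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $k=n-m$ and $G(t)=(\exp t-1)/t$. Since $v(j!)\leq j-1$, the power series shows that $G(t)$ is a unit and $v(G(t)-G(t'))=v(t-t')-1$ when $v(t),v(t')>1$. By \eqref{psi}, we have $r_m/r^*=G(k\log U)/G(k\log W)$. Finally, $v(k\log U-k\log W)=\|(U/W)^k\|=d(m,n)$.

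(2) This follows from (1).

(3) Suppose that $m+k$ and $m+2ok$ are neighbors of $m$, with $o\in\ZZ_2^*$. By (1), we have $d=\|W^k\|\leq1$. By \eqref{psi} and \eqref{psiodd}, the element $\psi(2k)/\psi(k)-1$ has positive valuation. But it equals $(U^k-W^k)/(W^k+1)$, of valuation $d-v(W^k+1)\leq0$.

(4) Two close pairs of the same level give a close pair of higher level, by Lemma~\ref{cluster}. So suppose that $2\leq d(m,m')<d(n,n')$. By (2), we have $d(m,n)=d(m,m')-1\geq1$, and by (1) this cannot exceed $1$. Thus $d(m,n)=1$ and $d(m,m')=2$. By \eqref{square} these levels are consecutive, contrary to (3).
\end{proof}

\subsection{Configurations of type I}

\begin{prop}\label{typeI}
A configuration of type I has size at most five.
\end{prop}

\begin{proof}
By Lemma~\ref{cluster}, the size is the number of discs plus the number of levels. If $m,n$ are not neighbors, then $\|U^{m-n}\|=\tau$, which determines $v_2(m-n)$. Three integers cannot have pairwise differences of the same valuation, so there are at most two discs.

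Every level $s$ satisfies $\|U^{2^s}\|-\|W^{2^s}\|=\tau>0$. By \eqref{square}, a positive difference of this form strictly increases from $s$ to $s+1$ when $\|W^{2^s}\|<1$. Hence at most one level has $d\leq1$. At most one has $1<d<2$ by \eqref{square}, and at most one has $d\geq2$ by Lemma~\ref{close}.
\end{proof}

\section{Configurations of type II}\label{sec:zero}

This section proves the following result. Its second assertion follows from the first and Lemma~\ref{close}(4), by removing one member of the close pair.

\begin{prop}\label{typeII}
A configuration of type II without close pairs has size at most five. Hence every configuration of type II has size at most six.
\end{prop}

\subsection{Passing to characteristic two}

Assume that there is no close pair. Lift $\alpha,\beta,w,u$ to $F$, and let $X_m,Y_m$ be the resulting lifts of $x_m,y_m$. We multiply pairs coordinatewise, and the valuation of a pair is the smaller of its two valuations. The pair $S_m=(\langle X_m\rangle,\langle Y_m\rangle)$ has the form $S_0P^m$, so it is defined for all $m\in\ZZ_2$.

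For $m\in M$, let $Z_m\in\Bbbk\setminus\{0,1\}$ be the residue of $X_m$. Two elements are neighbors exactly when these residues agree. With $\ell_Z(a,b)=Za+(1+Z)b$, we have
$$E_m:=X_m+Y_m+1=\ell_{Z_m}(S_m-1).$$
For a unit $X$ with residue $\bar X$, put $\kappa(X)=v(X-\bar X)$. For a pair of principal units, put $\sigma(a,b)=(b-1)/(a-1)$.

\begin{lemma}\label{basic}
Let $m\in M$ and $Z=Z_m$.
\begin{enumerate}
\item $E_m/\varpi$ is a unit with residue $\sqrt{Z(1+Z)}$.
\item $\kappa(X_m/Y_m)\geq\|S_m\|$. If $\|S_m\|<1$, then equality holds, and $S_m-1$ is a multiple of $(1/Z,1/(1+Z))$ up to terms of higher valuation. In particular, its leading term determines $Z$.
\item Let $m+k$ be a neighbor of $m$, and $d=d(m,m+k)$. Then both coordinates of $P^k-1$ have valuation $d$, and
$$v(E_{m+k}-E_m)=1+d/2,\qquad v\bigl(\sigma(P^k)-X_m/Y_m\bigr)=1-d/2.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma~\ref{tilt}(2). If $\|S_m\|<1$, then $\ell_Z$ annihilates the leading term of $S_m-1$. Since $Z\neq1+Z$, this gives (2).

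For (3), put $n=m+k$ and $N_m=(1+X_m)(1+Y_m)=(1+X_m)(X_m+E_m)$. As $d<2$, Lemma~\ref{tilt} gives $v(X_m-X_n)=d$ and $E_m-E_n\equiv\varpi\sqrt{N_m-N_n}\pmod{\varpi^2}$. Moreover,
$$N_m-N_n=(X_m-X_n)(1+X_m+X_n+E_m)+(1+X_n)(E_m-E_n).$$
If $c=v(E_m-E_n)\leq d$, then $c\geq1+c/2$, which is impossible. So $v(N_m-N_n)=d$ and $c=1+d/2$. The remaining assertions follow from $E_n-E_m=X_m(P_1^k-1)+Y_m(P_2^k-1)$, where $P=(P_1,P_2)$.
\end{proof}

We will use (1) together with the following observation. For $\lambda\in\Bbbk^2$, the equation
\begin{equation}\label{quad}
\ell_Z(\lambda)^2=Z(1+Z)
\end{equation}
has at most two solutions $Z$, since it has degree at most two and the coefficient of $Z$ is nonzero.

From now on we regard $M$ as a subset of $\ZZ_2$. A change of index $m\mapsto(m-\mu)/\mu'$ replaces $S_0,P$ by $S_\mu,P^{\mu'}$ and shifts all levels equally. We may therefore assume that $M$ has both even and odd elements and that $\|S_1\|\leq\|S_0\|$. Put $\rho=\|P\|$. If neighbors exist, then $\sigma(P)$ is a unit; let $\theta$ be its residue and $\kappa_0=\min(\rho,\kappa(\sigma(P)))$.

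\begin{lemma}\label{pair}
Let $m$ belong to a pair of neighbors of level $s$. Then:
\begin{enumerate}
\item the pair has $d=2^s\rho$, and $Z_m/(1+Z_m)=\theta^{2^s}$;
\item $\min(\|S_m\|,2^s\kappa_0)\leq1-2^{s-1}\rho$;
\item if $\|S_m\|<\min(1,2^s\rho)$, then the minimum of $\|S_m\|$, $2^s\kappa_0$, $1-2^{s-1}\rho$ is attained at least twice.
\end{enumerate}
\end{lemma}

\begin{proof}
If $v_2(k)=s$, then \eqref{odd} gives $v(\sigma(P^k)-\sigma(P)^{2^s})\geq2^s\rho$. So $\sigma(P^k)$ has residue $\theta^{2^s}$, and $\min(2^s\rho,\kappa(\sigma(P^k)))=2^s\kappa_0$. Lemma~\ref{basic} now gives (1). It also gives (2) and (3), by comparing the valuations of $X_m/Y_m-\theta^{2^s}$, of $\sigma(P^k)-\theta^{2^s}$, and of their difference.
\end{proof}

We distinguish three cases, which cover all possibilities.

\subsection{The case $\|S_0\|\geq1$ and $\rho\geq1/2$}\label{caseA}

Suppose that $2^j\rho\geq2$, and consider a residue class modulo $2^j$ on which $\|S_m\|\geq1$. It contains no pair of neighbors, since such a pair would be close. The residue of $(S_m-1)/\varpi$ is constant on it. So by \eqref{quad} it contains at most two elements of $M$.

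If $\rho\geq1$, this gives $|M|\leq4$. If $\rho<1$, it shows that $M$ has at most four even elements. For odd $m$, the leading term of $S_m-1$ is then that of $P-1$. Two odd elements would therefore be neighbors with $Z_m/(1+Z_m)=\theta$, and their level would be $1$. Lemma~\ref{pair}(1) would give $\theta^2=\theta$, which is impossible. Thus $|M|\leq5$.

\subsection{The case $\|S_0\|<\min(1,2\rho)$}\label{caseB}

On each parity class, $\epsilon=\|S_m\|$ and the leading term of $S_m-1$ are constant. So each parity class of $M$ is a cluster, and Lemma~\ref{pair}(3) applies to all its pairs.

Suppose that levels $s<s'$ occur in one class. If $\epsilon<2^s\kappa_0$, then $\epsilon$ equals both $1-2^{s-1}\rho$ and $1-2^{s'-1}\rho$, which is absurd. If $\epsilon>2^s\kappa_0$, then $2^s\kappa_0=1-2^{s-1}\rho$, and at level $s'$ the minimum is attained only by $1-2^{s'-1}\rho$. Hence $\epsilon=2^s\kappa_0$. It follows that each class has at most two levels, and so at most three elements.

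If both classes have three elements, then $\|S_1\|=2^s\kappa_0$ and $\|S_0\|=2^r\kappa_0$, where $r\neq s$ by Lemma~\ref{cluster}. Then $\|S_0\|\geq2\|S_1\|$, so $\|S_1\|=\rho$ and $\|S_0\|\geq2\rho$. This is a contradiction, so $|M|\leq5$.

\subsection{The case $\rho<1/2$ and $\|S_0\|\geq2\rho$}\label{caseC}

After a change of index preserving parity, we may assume that $1\in M$ and that $m=0$ maximizes $\min(1,\|S_m\|)$ on $\ZZ_2$. Put
$$\nu=v/\rho,\qquad g=1/\rho,\qquad e=\min(1,\|S_0\|)/\rho,$$
so that $2\leq e\leq g$. We write $O(c)$ for a term with $\nu\geq c$. Put also
$$z=Z_1,\qquad\pi=X_1-z,\qquad q=S_0-1,\qquad P_0=\Bigl(1+\frac\pi z,\ 1+\frac\pi{1+z}\Bigr).$$
Then $\nu(\pi)=1$ and $\|S_1/P_0\|=v(E_1)=1$. Since $P=S_1/S_0$, we obtain
\begin{equation}\label{model}
S_m=S_0P_0^mV^m\qquad\text{with}\quad V=1+O(e).
\end{equation}
In particular, $\theta=z/(1+z)$ and $\kappa_0=\rho$. So neighbors of level $s$ have residue $z^{2^s}$. We will often use that $z^{2^s}\ne z^{2^{s+1}}$ for all $s$.

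Call $m\in M$ \emph{outer} if $2^{v_2(m)}<e$, and \emph{inner} otherwise. For outer $m$ with $v_2(m)=j$, equation \eqref{model} and Lemma~\ref{basic}(2) give
$$\nu(S_m-1)=2^j,\qquad Z_m=z^{2^j}.$$
For inner $m$ we have $\nu(S_m-1)\geq e$, with equality if $e<g$.

We partition $M$ into clusters called \emph{blocks}. The outer blocks are the nonempty sets $C_j=\{m\in M:v_2(m)=j\}$ with $2^j<e$. Two inner elements lie in the same block if they are neighbors of a level $s$ with $2^s>e$. By Lemma~\ref{cluster}, $|M|$ is the number of blocks plus the number of levels occurring inside blocks.

\medskip\noindent\emph{Step 1: levels inside blocks.}
If a level $s$ occurs in $C_j$, then Lemma~\ref{pair} gives
\begin{equation}\tag{O}
g=2^j+2^{s-1},\qquad z^{2^s}=z^{2^j},\qquad\text{and hence } s\geq j+2.
\end{equation}
If it occurs in an inner block, then $e<g$ by Lemma~\ref{pair}(2), and Lemma~\ref{pair}(3) gives
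\begin{equation}\tag{I}
g-e=2^{s-1},\qquad2^s>e.
\end{equation}
Each of (O) and (I) determines $s$, so each occurs at most once.

\medskip\noindent\emph{Step 2: labels.}
Choose a representative $m$ in each block other than $C_0$. As $m$ is even, \eqref{model} gives
\begin{equation}\label{expand}
E_m=B_m+\ell_{Z_m}(qP_0^m)+O(2e),\qquad B_m=\sum_{l\geq1}\binom ml c_l(Z_m)\pi^l,
\end{equation}
where $c_l(Z)=Zz^{-l}+(1+Z)(1+z)^{-l}$. Since $\nu(E_m)=g$, we have $\nu(B_m)\geq e$. Recall that $\binom ml$ is odd exactly when every nonzero binary digit of $l$ occurs in $m$. Also, $c_l(z^{2^j})=0$ exactly when $\theta^{l-2^j}=1$. Thus $B_m=0$ for outer $m=2^j$. For outer $m$ with binary expansion $2^j+2^i+\cdots$, where $j<i$ are the two lowest places, we get
\begin{equation}\label{nuB}
\nu(B_m)=\begin{cases}2^i&\text{if }z^{2^i}\neq z^{2^j},\\2^i+2^j&\text{if }z^{2^i}=z^{2^j}.\end{cases}
\end{equation}

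Call $m$ \emph{exceptional} if $e$ is not a power of two and $\nu(B_m)=e$. Then $m$ is outer and
\begin{equation}\tag{X}
e=2^j+2^i,\qquad j=v_2(m)<i,\qquad z^{2^i}=z^{2^j}.
\end{equation}
Only the representative of $C_{v_2(e)}$ can be exceptional.

Give every other representative the \emph{label} $(\delta_m,Z_m)$. Here $\delta_m\in\{0,1\}$ is the parity of $\binom me$ if $e$ is a power of two, and $\delta_m=0$ otherwise. By \eqref{expand},
\begin{equation}\label{label}
\nu\bigl(E_m-\ell_{Z_m}(S_{\delta_me}-1)\bigr)>e.
\end{equation}
If $e=g$, then \eqref{quad} allows at most two labels for each value of $\delta$. If $e<g$, then $\nu(S_{\delta e}-1)=e$ by maximality. In this case $\ell_{Z_m}$ annihilates the leading term of $S_{\delta_m e}-1$, so there is at most one label for each $\delta$.

\medskip\noindent\emph{Step 3: repeated labels.}
Two inner representatives with the same label would lie in the same block. So, with one exception for each label, every labelled representative $m$ is outer and has a neighbor $n$ with $v_2(n)>s:=v_2(m)\geq1$. We claim that such an $s$ satisfies one of the following:
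\begin{enumerate}
\item[(a)] $g-e=2^{s-1}$;
\item[(b)] $g-e>2^{s-1}$ and $e\in2^s+2^{s+1}\ZZ$;
\item[(c)] $g-e<2^{s-1}$ and $g\in2^{s-1}+2^s\ZZ$.
\end{enumerate}
Each of these determines $s$, so each occurs at most once.

To prove the claim we may assume that $\delta_m=0$. Indeed, if $\delta_m=1$, then the change of index $l\mapsto(l-e)/(1-e)$ preserves our normalizations and sends even $l$ to $l-e$ modulo $2e$. Now $\nu(B_m)>e$. Put $Z=z^{2^s}$. By \eqref{expand},
$$E_m-E_n=(B_m-B_n)+\Xi+O(2e),\qquad\Xi=\ell_Z\bigl(q(P_0^m-P_0^n)\bigr).$$
The left side has $\nu=g+2^{s-1}$ by Lemma~\ref{basic}(3). We have $B_m-B_n\in\Bbbk[[\pi^{2^s}]]$ and $\nu(\Xi)\geq e+2^s$, where $e+2^s<2e$. If $g-e<2^{s-1}$, it follows that $\nu(B_m-B_n)=g+2^{s-1}$, which gives (c).

Suppose that $g-e>2^{s-1}$. The leading terms of $q$ and of $P_0^m-P_0^n$ are both multiples of $(1/Z,1/(1+Z))$, the former by \eqref{label}. Since $1/Z+1/(1+Z)\neq0$, we have $\nu(\Xi)=e+2^s$. Hence $\nu(B_m-B_n)=e+2^s$, and $2^s$ divides $e$. Suppose that $2^{s+1}$ divides $e$. The monomial $\pi^{e+2^s}$ does not occur in $B_n\in\Bbbk[[\pi^{2^{s+1}}]]$, so it occurs in $B_m$. Thus all nonzero binary digits of $e$ occur in $m$. In the notation of \eqref{nuB}, $2^i$ then divides $e$, and $e<\nu(B_m)<2^{i+1}$. So $e=2^i$ and $\delta_m=1$, a contradiction. This gives (b).

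\medskip\noindent\emph{Step 4: counting.}
We have shown that $|M|$ is at most $1$ (for $C_0$), plus the number of labels, plus the number of the events (O), (I), (X), (a), (b), (c) that occur. Table~\ref{tab} lists the possibilities. Every row gives $|M|\leq5$, so it remains to justify the last column.

\begin{table}[htb]
\centering
\begin{tabular}{|c|c|c|l|}
\hline
 & $e$ a power of $2$ & Labels & Events that can occur together\\ \hline
$e=g$ & yes & $\leq4$ & none\\
$e=g$ & no & $\leq2$ & (c), and one of (X), (O)\\
$e<g$ & yes & $\leq2$ & (O), and one of (a), (I)\\
$e<g$ & no & $\leq1$ & (O), and two of: (X) or (b); (a) or (I); (c)\\ \hline
\end{tabular}
\medskip
\caption{Contributions to $|M|-1$}\label{tab}
\end{table}

If $e=g$, then (I), (a), (b) are impossible. If $e$ is a power of two, then (X), (b), (c) are impossible; for the last two, recall that $2^s<e$. If $g$ is a power of two, then (O) is impossible. The events (a) and (I) exclude each other, since $2^s<e$ in one and $2^s>e$ in the other. So do (X) and (b), which concern the same representative. If $e=g$ and both (X) and (O) occur, then $i=s-1$ and $z^{2^{s-1}}=z^{2^s}$, which is impossible.

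In the last row, suppose that (c) occurs at level $s'$ and that (a) or (I) occurs at level $s$. Then $s<s'$, so the latter event is (a). There is only one label, so $z^{2^s}=z^{2^{s'}}$ and $s'\geq s+2$. Thus $2^{s+1}$ divides $g$, and the two lowest binary digits of $e=g-2^{s-1}$ are $2^{s-1}$ and $2^s$. Either of (X) and (b) would now give $z^{2^{s-1}}=z^{2^s}$, so neither occurs. This completes the proof of Proposition~\ref{typeII}. \qed

\begin{example}
For Berstel's sequence we have $\rho=1/3$. The discs are $\{0,6\}$ and $\{1,4,13,52\}$, and $\{4,52\}$ is the close pair. After removing $52$ we are in the second row of Table~\ref{tab}. The pair $\{1,13\}$ gives (O), and the pair $\{0,6\}$ gives (c).
\end{example}

\section{Configurations of type III}\label{sec:inc}

\subsection{A large gap}

Consider a configuration of type III with elements $m_1<\dots<m_7$. Put
$$\tau_i=v(x_{m_i}),\qquad k_i=m_{i+1}-m_i,\qquad s_i=v_2(k_i),\qquad n_i=\tau_{i+1}-\tau_i=k_iv(w).$$

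\begin{prop}\label{gap}
We have $n_5\geq104$ and $k_5\geq104\min(k_3,k_4)$.
\end{prop}

\begin{proof}
Let $\phi(s)=\|\langle u\rangle^{2^s}\|$. For $i\leq6$ we have $v(u^{k_i}-1)=v(x_{m_{i+1}}-x_{m_i})=\tau_i$. So $\tau_i=\phi(s_i)$ whenever $\tau_i>0$, and in particular $s_2<\dots<s_6$. If $\tau_i>1$ and $i\leq5$, then \eqref{square} gives $n_i=s_{i+1}-s_i$. Therefore
\begin{equation}\label{tower}
n_i\in\ZZ_{>0}\quad\text{and}\quad v_2(n_{i+1})=v_2(n_i)+n_i\qquad(\tau_i>1,\ i\leq5).
\end{equation}
In particular, we are done if $\tau_4>1$ and $8\mid n_4$, for then $n_5\geq2^{n_4+3}\geq256n_4$.

\medskip\noindent\emph{Case 1: $\tau_3<2$.}
Lift to $F$ as before. Write $X_i,Y_i$ for the lifts of $x_{m_i},y_{m_i}$, and put $E_i=X_i+Y_i+1$. Let $\tilde U$ be the principal part of the lift of $u$, and $\rho=\|\tilde U\|$. By Lemma~\ref{tilt}(1), we have $\min(2,\phi(s))=\min(2,2^s\rho)$. So $\mu_i:=\tau_i/\rho$ equals $2^{s_i}$ when $0<\tau_i<2$ and $i\leq6$. Since $v_2(\mu_3-\mu_2)=s_2$, the rational number $v(w)/\rho$ is a $2$-adic unit. With $1+\pi=\tilde U^{\rho/v(w)}$ we can therefore write
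$$\langle Y_i\rangle=(1+q)(1+\pi)^{\mu_i},\qquad v(\pi)=\rho,\qquad v_2(\mu_{i+1}-\mu_i)=s_i,$$
where $q$ does not depend on $i$.

Let $i\leq4$ and $0<\tau_i<2$. Then $v_2(\mu_{i+1})>s_i$ and $\|Y_{i+1}\|>\tau_i$, so $v(q)>\tau_i$. By Lemma~\ref{tilt}(2),
$$X_i=\pi^{\mu_i}+q(1+\pi)^{\mu_i}+E_i,\qquad v(E_i)=1+\tau_i/2.$$
Put $\gamma_i=\langle X_i\pi^{-\mu_i}\rangle$ and $f(\tau)=\min(v(q)-\tau,1-\tau/2)$. Then $\|\gamma_i\|\geq f(\tau_i)$, with equality unless $v(q)=1+\tau_i/2$. The inequality also holds if $\tau_1=0$, because then $E_1=Z(\gamma_1-1)+(1+Z)q$ with $Z\in\Bbbk^*$, and $v(E_1)=1$.

Now let $i\in\{3,4\}$ with $\tau_i<2$. We have
$$(\gamma_i/\gamma_{i-1})^{k_{i-2}}=(\gamma_{i-1}/\gamma_{i-2})^{k_{i-1}}.$$
Moreover $s_{i-2}\leq s_{i-1}$; note that $s_1=v_2(\mu_2)=s_2$ if $\tau_1=0$. So $\|\gamma_i/\gamma_{i-1}\|\geq\|\gamma_{i-1}/\gamma_{i-2}\|$, whence $\|\gamma_i\|\geq f(\tau_{i-1})>f(\tau_i)$. This forces $v(q)=1+\tau_i/2$.

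It follows that $v(q)=1+\tau_3/2<2$ and $\tau_4\geq2$. Since $\|Y_4\|\geq2$, we get $v(q)=2^a\rho$, where $a=v_2(\mu_4)>s_3$. Thus $(2^a-2^{s_3-1})\rho=1$ and $v_2(\rho)=1-s_3$. Also $\phi(a)<2\leq\tau_4$, so $s_4\geq a+1\geq s_3+2$. Hence $v_2(n_4)=s_4+v_2(\rho)\geq3$, and we are done.

\medskip\noindent\emph{Case 2: $\tau_3\geq2$.}
We use \eqref{tower}. If $n_3\geq2$, then $8\mid n_4$. So let $n_3=1$. Then $\tau_2\leq1$, since otherwise $n_3$ is even, and $n_4\equiv2\pmod4$. If $n_4\geq6$, then $n_5\geq128$. It remains to exclude
$$n_3=1,\qquad n_4=2,\qquad n_5\in\{8,24,40,56,72,88\}.$$
Put $w'=w^{k_3}$, $u'=u^{k_3}$ and $N=3+n_5$, so that $N\equiv11\pmod{16}$. The equations for $m_3,m_4,m_5$ have determinant
$$\pm(w'-u')(w'-1)(u'-1)(w'+u'+1)=0.$$
Hence $w'=-1-u'$ and $y_{m_3}=(2+u')/(1+2u')$. With $\eta=(u'-1)/(u'+1)$ we have $v(\eta)=\tau_3-1\geq1$, $u'=(1+\eta)/(1-\eta)$ and $y_{m_3}=(3-\eta)/(3+\eta)$. Therefore
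$$\log y_{m_6}=N\log u'+\log y_{m_3}=2\eta\sum_{j\geq0}\frac{N-3^{-2j-1}}{2j+1}\,\eta^{2j}.$$
The left side has valuation $\tau_6=\tau_3+N$, so the sum has valuation $N$. All its coefficients are divisible by $8$, and that of $\eta^2$ is not divisible by $16$. So the terms with $j\geq1$ add up to an element of valuation $2\tau_3+1$. The constant term has valuation $v_2(3N-1)<N$. Thus $v_2(3N-1)=2\tau_3+1$. As $3N-1\in\{32,80,128,176,224,272\}$, we get $\tau_3\in\{2,3\}$.

Let $s_2+i$ be the last $s$ with $\phi(s)\leq1$, so that $\phi(s_2+i)=2^i\tau_2\in(1/2,1]$ and $s_3>s_2+i$. If $2^i\tau_2<1$, then by \eqref{square} no later value of $\phi$ is an integer. So $\tau_2=2^{-i}$ and $n_2\in2^{-i}\ZZ$. But $v_2(n_2)=v_2(n_3)+s_2-s_3<-i$, a contradiction.
\end{proof}

\subsection{Heights}

Let $H$ denote the absolute logarithmic Weil height. We multiply points of $\mathbb P^2(\overline\QQ)$ with nonzero coordinates coordinatewise. Then $H(TT')\leq H(T)+H(T')$, $H(T^{-1})\leq2H(T)$, and $H(T^k)=kH(T)$ for $k\geq0$. The cross product of two distinct points $C,V$ has height at most $H(C)+H(V)+\log2$.

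\begin{lemma}\label{pade}
Let $T,C\in\mathbb P^2(\overline\QQ)$, where the coordinates of $T$ are nonzero and have sum zero. Suppose that $\sum_iC_iT_i^N=0$.
\begin{enumerate}
\item If $N=1$ and $C\neq(1:1:1)$, or if $N=3$, then $H(T)\leq H(C)+\log2$.
\item If $N=2n\geq2$, then $H(T)\leq H(C)/n+\log8$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $N=1$ we have $T=C\times(1:1:1)$. For $N=3$, the point $V=T\times(1:1:1)$ satisfies $\sum V_iT_i^3=0$. If $C=V$, then again $T=C\times(1:1:1)$. Otherwise $T^3=C\times V$, so $2H(T)\leq H(C)+2\log2$.

(2) Write $T=(z_2-z_3:z_3-z_1:z_1-z_2)$ and $f(t)=\prod_i(t-z_i)$. For $i,j\in\{1,2,3\}$ put
$$V_{ij}=(T_1T_2T_3/T_i)^{2n}\operatorname*{Res}_{t=z_i}\frac{dt}{f(t)^n(t-z_j)}.$$
By the binomial series, $V_{ij}$ is a form of degree $n$ in $T$ with integer coefficients. Their absolute values add up to $\binom{3n-1}{n}$ or $\binom{3n-1}{n-1}$, hence to at most $2^{3n-1}$. By the residue theorem, $\sum_iV_{ij}T_i^{2n}=0$.

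Suppose that $(V_{ij})$ has rank at most one. The $f/(t-z_j)$ form a basis of the polynomials of degree at most two. So there is a nonzero $p$ of degree at most one such that $p/f^{n+1}$ has no residues. This function has a rational antiderivative with at most $3n$ poles and a zero of order at least $3n+1$ at infinity, which is impossible. Hence some column $V$ is linearly independent of $C$. Then $T^{2n}=C\times V$, so $2nH(T)\leq H(C)+nH(T)+3n\log2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{config}]
Suppose that there is a configuration of size seven over a number field $K$. By Propositions~\ref{typeI} and \ref{typeII}, it has type III under every embedding $K\to\CC_2$. All embeddings order $M$ in the same direction, because $v_2(k_3)<v_2(k_4)$ and reversing the order exchanges $k_3$ and $k_4$.

Put $\Lambda=(w:u:1)$. By Proposition~\ref{gap}, under each embedding one of $w/u$, $u$, $1/w$ has valuation at most $-104/k_5$. Each of these three numbers has height at most $H(\Lambda)$. So $3k_5H(\Lambda)\geq104\log2>72$.

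Choose $i\in\{3,4\}$ with $k_5\geq104k_i$. Put $k=m_6-m_i$ and $L=kH(\Lambda)$. Then $L>24$ and $\log2<0.03L$. Lemma~\ref{pade}(1) with $N=1$ and $C=\Lambda^{k_i}$ gives $H(T_{m_i})\leq L/104+\log2<0.04L$. Since $\Lambda^k=T_{m_6}T_{m_i}^{-1}$, we get
$$H(T_{m_i}^{-1})<0.08L,\qquad H(T_{m_6})>0.92L.$$

Let $\lambda=(m_7-m_i)/k>1$. For $N\geq1$, Lemma~\ref{pade} applies to $T=T_{m_6}$ and $C=T_{m_7}T_{m_6}^{-N}=T_{m_i}^{1-N}\Lambda^{(\lambda-N)k}$. Here
$$H(C)\leq\bigl(0.08(N-1)+\max(\lambda-N,\,2N-2\lambda)\bigr)L.$$
If $\lambda\leq11/3$, choose $N\in\{1,2,3\}$ with $-1/3\leq\lambda-N\leq2/3$. Then $H(T_{m_6})/L$ is at most $0.16+2/3+0.03$ for odd $N$, and at most $0.08+2/3+0.09$ for $N=2$. If $\lambda>11/3$, choose $N=2n\geq4$ with $-2/3\leq\lambda-N\leq4/3$. Then $H(T_{m_6})/L\leq0.16+(4/3-0.08)/n+0.09$. In every case $H(T_{m_6})<0.88L$, a contradiction.
\end{proof}

\section{Complete symmetric polynomials}

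\subsection{Configurations of size six}

Theorem~\ref{config} handles five complete symmetric polynomials. To handle four, we examine the case of equality in Proposition~\ref{typeII}.

\begin{prop}\label{six}
A configuration of type II and size six over $\overline\QQ_2$ has at most two discs.
\end{prop}

\begin{proof}
There is a close pair $\{n,n'\}$. Remove $n'$ and apply Section~\ref{sec:zero} to the other five elements, which meet every disc. We keep the indexing of that section, and adjust $W,U$ so that $P^\sharp=(W,U)$.

We first claim that, if $\|S_1\|<1$, then the classes $0$ and $2^j$ modulo $2^{j+1}$ cannot each contain two elements that are not neighbors. Suppose that they do, and let $m\in M$ be odd. Since $0<\|\langle x_m\rangle\|<1$, some element $\gamma$ of the inertia group of $\QQ_2$ moves $x_m$. The pairs of principal units $D_l=(\gamma x_l/x_l,\gamma y_l/y_l)$ have the form $D_0D^l$. For $l\in M$ we have
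$$D_l-1=(\gamma x_l-x_l)(1/x_l,-1/y_l).$$
So $\|D_l/D_{l'}\|=\min(\|D_l\|,\|D_{l'}\|)$ when $l,l'$ are not neighbors. Our four elements therefore have $\|D_l\|\geq\|D^{2^{j+1}}\|$, whence $\|D^{2^j}\|\geq\|D^{2^{j+1}}\|$. Thus $D^{2^j}=1$, and $D_l=1$ for these four elements. It follows that $D_m\ne1$ has $2$-power order. Then $x_m/y_m=-\sigma(D_m)$ lies in a field generated over $\QQ_2$ by roots of unity of $2$-power order. Its residue field is $\FF_2$, which contradicts $Z_m\neq0,1$.

The claim with $j=1$ excludes \S\ref{caseA}. In \S\ref{caseB} there are at most two discs. So we are in \S\ref{caseC}, and the bound in one row of Table~\ref{tab} is attained. Either (O) occurs, or we are in the second row with (X), or we are in the first row.

\emph{Suppose that \textup{(O)} occurs.} Its pair has $1<d<2$. By Lemma~\ref{close}(2), its members are neighbors of $n$ of a level $l$ with $2^l=2^s-g=2^{s-1}-2^j$. So $l=j$ and $s=j+2$. Hence $z\in\FF_4$, $g=3\cdot2^j$, $n$ is even, and $Z_n=z^{2^j}$. In the second row, the residues in the two labels are $Z_n$ and, by (c), $z^{2^{j+1}}$. In the third row $e=2^{j+1}$, so neither (a) nor (I) occurs and the bound is not attained. In the last row one of (a), (I), (c) occurs, so the residue in the label is a power of $z$. Thus all $Z_m$ lie in $\FF_4\setminus\FF_2$, which has two elements.

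\emph{Suppose that \textup{(X)} occurs in the second row.} Then $g=2^j+2^i$ with $i\geq j+2$. Let $k=2^{i+1}$ and $d=k\rho\in(1,2)$. By Lemma~\ref{tilt}(1), $\psi(k)$ has residue $\theta^k$. Define units $x,y$ by $x+y=1$ and $x/y=-\psi(k)$, with lifts $X,Y$. Then $(x,y)$ and $(xW^k,yU^k)$ form an auxiliary pair of neighbors at distance $d$. Lemmas~\ref{close}(1) and \ref{basic}(3) give
$$v(x/y-r_n)=d-1>2^j\rho,\qquad v\bigl(\sigma(P^k)-X/Y\bigr)=1-d/2=2^j\rho.$$
Since $\kappa(\sigma(P^k))\geq k\rho$, we get $Z_n=z^k$ and $\kappa(X_n/Y_n)=2^j\rho$. By Lemma~\ref{basic}(2), $n$ lies in $C_j$. So $z^{2^{i+1}}=z^{2^j}=z^{2^i}$, which is impossible.

\emph{Suppose that we are in the first row.} The four even elements have distinct labels. No two are neighbors, by Step~3 and Lemma~\ref{pair}(2). For each of them put
$$\varepsilon_m=\ell_{Z_m}(q)+\delta_mc_g(Z_m)\pi^g-\varpi\sqrt{Z_m(1+Z_m)}.$$
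By \eqref{expand} and \eqref{nuB}, the first two terms add up to $E_m+O(g+2^j)$ if $m\in C_j$, and to $E_m+O(2g)$ if $m$ is inner. By Lemma~\ref{tilt}(2), we get $\nu(\varepsilon_m)=g+2^{j-1}<3g/2$ in the first case and $\nu(\varepsilon_m)\geq3g/2$ in the second.

The four linear forms $\ell_{Z_m}(q)+\delta_mc_g(Z_m)\pi^g$, in $\pi^g$ and the two coordinates of $q$, satisfy a nontrivial relation with coefficients $b_m\in\Bbbk$. All $b_m$ are nonzero. Otherwise, since two forms with the same $\delta$ are independent, some $m$ in the relation is alone with its value of $\delta$. This forces $c_g(Z_m)=0$, so $Z_m$ is a third solution of the equation \eqref{quad} for the other value of $\delta$.

Now $\sum b_m\varepsilon_m$ lies in $\Bbbk\varpi$ and has $\nu>g$, so it is zero. The valuations just computed show that none of the four elements is outer. This contradicts our first claim, with $2^j=g$.
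\end{proof}

\subsection{The criterion}

We can now return to the question from which we started.

\begin{theorem}\label{hthm}
Let $A$ be a set of positive integers and $I=(h_a:a\in A)\subset\CC[t_1,t_2,t_3]$.
\begin{enumerate}
\item If $|A|\geq5$, then every zero of $I$ is proportional to a point whose nonzero coordinates are roots of unity. This fails for $A=\{2,4,11,50\}$.
\item If $|A|\geq4$, then $I$ contains a maximal regular sequence if and only if $A$ satisfies $(*)$ and $(\dag)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\xi\neq0$ be a zero of $I$, where $|A|\geq4$. If a coordinate of $\xi$ vanishes, then up to order and scaling $\xi=(1,\zeta,0)$, where $\zeta\neq1$ and $\zeta^{a+1}=1$ for all $a\in A$. Such a zero exists exactly when $(*)$ fails.

Suppose that no coordinate vanishes. The sequence $h_{m-2}(\xi)$ has generating function $t^2/\prod_i(1-\xi_it)$ and vanishes on $M=\{0,1\}\cup(A+2)$. Since $h_a(1,1,1)\neq0$, Lemma~\ref{double} shows that the $\xi_i$ are distinct. Thus
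$$h_{m-2}(\xi)=\sum_i\xi_i^m\prod_{j\neq i}(\xi_i-\xi_j)^{-1},$$
and $M$ consists of solutions of an equation $\alpha w^m+\beta u^m=1$ with $w=\xi_1/\xi_3$ and $u=\xi_2/\xi_3$. Theorem~\ref{main} now gives (1). For the example, take the roots of $t^3-2t^2+4t-4$. They give Berstel's sequence and do not all have the same modulus.

Suppose that $(w,u)$ has finite order $N$, necessarily at least $3$. The $x_m$ lie on the two circles $|x|=|\alpha|$ and $|1-x|=|\beta|$, so they take only the values $x_0$ and $x_1$. Hence $(\dag)$ fails. Conversely, if $(\dag)$ fails for $N$, then any three distinct $N$th roots of unity give a zero of $I$.

It remains to show that $(*)$ and $(\dag)$ exclude zeros with $(w,u)$ of infinite order when $|A|=4$. Since $I$ is defined over $\QQ$, we may take $\xi$ algebraic. Embed it in $\overline\QQ_2$ and scale it so that $\min_iv(\xi_i)=0$. By $(*)$, the polynomials $h_a(1,t,0)=(t^{a+1}-1)/(t-1)$ have no common root in any field. So all $\xi_i$ are units. We obtain a configuration of size six and constant valuation, which has type II by Proposition~\ref{typeI}.

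Its discs are the classes of $M$ modulo the order $N$ of the residue of $(w,u)$, and $N$ is odd. If $N\geq3$, then Proposition~\ref{six} shows that $(\dag)$ fails for $N$. If $N=1$, then every element of $M$ lies in a pair of neighbors of level $0$. By Lemma~\ref{close}(3) there is no pair of level $1$, so $(\dag)$ fails for the modulus $4$.
\end{proof}

\end{document}
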